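# Shortest unitriangular factorizations of symplectic, spin and exceptional groups over the integers

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *unitriangular factorization* of a Chevalley group $G(R)$ over a commutative ring $R$ is an equality
$$G(R)=N_-(R)\,N(R)\,N_-(R)\cdots$$
with finitely many factors; here $N$ and $N_-$ are the unipotent radicals of two opposite Borel subgroups. The problem of finding the shortest such factorization was studied by Dennis and Vaserstein [DV] for $SL_n$. Vavilov, Smolensky and Sury [VSS, §1] formulate it for all Chevalley groups. They show that four factors suffice for elementary groups over rings of stable rank 1. Over rings of $S$-integers with infinitely many units, short factorizations exist for $SL_2$ [V, MRS], and Tavgen's rank reduction [T] carries them to all types.

Neither result applies to $\mathbb Z$, since $SL_2(\mathbb Z)$ has no unitriangular factorization at all. In rank at least 2, factorizations exist by the bounded generation theorems of Carter and Keller [CK] and Tavgen [T]; see [KPV] for a recent account. The lengths obtained in this way run to several dozen or more. The only short factorization over $\mathbb Z$ that we have found in the literature has length six, and concerns $SL_n(\mathbb Z)$ with $n\ge 82$ (see [DV] and [VSS, §2]).

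Here we find the exact length over $\mathbb Z$ for every simply connected simple group outside type $A$, with no restriction on the rank. It is five for $Sp_4(\mathbb Z)$. It is four in all other cases: for $Sp_{2n}(\mathbb Z)$ with $n\ge3$, for the split groups $\mathrm{Spin}_n(\mathbb Z)$ with $n\ge7$, and for the five exceptional groups.

We treat the unknown factors as an integer point of a cluster variety. Integrality is checked one prime at a time, on a toric chart and on the charts adjacent to it. These charts and their exchange binomials were constructed by Zelevinsky [Z] from a determinantal identity of [FZ]. We use them together with the mutation invariance proved in [BFZ]; for integrality arguments of this kind, compare [FWZ, §3.4]. A few mutations and Dirichlet's theorem reduce the problem to three divisibility conditions, which we solve by moving along a Pell conic. Raising a residue to a power by means of a quadratic unit is an idea of Carter and Keller [CK]. The use of primitive roots in such questions goes back to Cooke and Weinberger [CW]. We obtain the ones we need unconditionally from [GM, HB].

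Section 2 fixes the notation and states the result (Theorem 2.1). Section 3 deduces it from a statement about double cosets (Lemma 3.1), which is proved in Section 4. An example and some consequences are given in Section 5.

## 2. Main theorem

Let $G$ be a simply connected Chevalley–Demazure group scheme over $\mathbb Z$ with connected Dynkin diagram. Let $B=HN$ and $B_-=HN_-$ be opposite Borel subgroups. We write $\alpha_j$ for the simple roots, $a_{ij}=\alpha_j(\alpha_i^\vee)$ for the Cartan integers, $h$ for the Coxeter number, and $\varphi_j:SL_2\to G$ for the standard embeddings. Put
$$u_j(t)=\varphi_j\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad v_j(t)=\varphi_j\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad \bar s_j=\varphi_j\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The product of the $\bar s_j$ along a reduced word for the longest element $w_0$ of the Weyl group is denoted by $\bar w_0$. Conjugation by $\bar w_0$ interchanges $N$ and $N_-$.

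We abbreviate
$$\Gamma=G(\mathbb Z),\qquad U=N(\mathbb Z),\qquad V=N_-(\mathbb Z).$$
Let $\lambda(G)$ be the least number of factors in an equality $\Gamma=VUVU\cdots$.

**Theorem 2.1.** *Suppose that $G$ is not of type $A$. Then $\lambda(G)=5$ if $G$ is of type $B_2=C_2$, and $\lambda(G)=4$ otherwise.*

The proof uses the generalized minors of [FZ]. Let $\Delta_j\in\mathbb Z[G]$ be the function whose value at a point of $N_-HN$ is the $j$th fundamental weight of its $H$-component. Put
$$r_j(g)=\Delta_j(g\bar s_j),\qquad \rho_j(g)=\Delta_j(\bar s_j^{-1}g).$$
These functions are matrix coefficients of the $j$th fundamental representation, which gives the following properties.

* $\Delta_j$ and $r_j$ are left invariant under $N_-$.
* $\Delta_j$ and $\rho_j$ are right invariant under $N$ and under $\varphi_i(SL_2)$ for $i\ne j$.
* Right multiplication by $N$ changes $r_j$ by a multiple of $\Delta_j$. If $i\ne j$ is not adjacent to $j$, then $r_j$ is right invariant under $\varphi_i(SL_2)$.
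* Right multiplication by $\varphi_j(A)$ multiplies the row $(\Delta_j,r_j)$ by $A$.

By [FZ, Theorem 1.17],
$$\Delta_j(g)\,\Delta_j(\bar s_j^{-1}g\bar s_j)-\rho_j(g)\,r_j(g)=\prod_{i\ne j}\Delta_i(g)^{-a_{ij}}. \tag{2.1}$$

We call $g\in\Gamma$ *coprime* if the integers $\Delta_j(g)$ are pairwise coprime and prime to 6. In that case (2.1) shows that $r_j(g)$ is prime to $\Delta_j(g)$.

## 3. Main lemma

From now on $G$ is not of type $A$. Put $k=2$ in type $B_2$ and $k=1$ otherwise.

**Lemma 3.1.** *For every coprime $g\in\Gamma$ there is $v\in V$ such that $gv\in V(U\bar w_0)^kU$.*

The proof occupies Section 4. Two more lemmas are needed to deduce the theorem.

**Lemma 3.2.** *Every coset $gV$ in $\Gamma$ contains a coprime element.*

*Proof.* The functions $F_j(v)=\Delta_j(gv)$ are integer polynomials on the affine space $N_-$. Let $Y\subset N_-$ be the closed subscheme where at least two of them vanish. The zero sets of the $\Delta_j$ in $G(\mathbb C)$ are distinct irreducible divisors, namely the closures of the cells $B_-\bar s_jB$. Since $gN_-B$ is open in $G$, the generic fibre of $Y$ has codimension at least 2. Hence $Y(\mathbb F_p)$ has density $O(p^{-2})$ in $N_-(\mathbb F_p)$.

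Over any field, $G=N_-HNN_-$ (the Gauss decomposition; see [SSV]). So for each prime $p$, some point of $N_-(\mathbb F_p)$ is a zero of no $F_j$. Consider the points of $V$ at which all $F_j$ are prime to 6, and which avoid $Y$ modulo every $p\le X$. By the Chinese remainder theorem, their density has a positive lower bound independent of $X$.

Ekedahl's theorem [E] says that, for $Y$ of codimension at least 2, the upper density of the integer points lying in $Y$ modulo some $p>X$ tends to 0 as $X\to\infty$. The lemma follows. $\square$

**Lemma 3.3.** *We have $\lambda(G)\ge4$, and $\lambda(Sp_4)\ge5$.*

*Proof.* Since $N\cap B_-=1$, the identity is the only element of $H(\mathbb Z)$ in $VUV$. This proves the first claim.

Write $Sp_4$ in $2\times2$ blocks. The Levi subgroup $GL_2$ normalizes both block unitriangular subgroups. So each element of $VUVU$ has the form
$$\begin{pmatrix}1&0\\S_1&1\end{pmatrix}\begin{pmatrix}1&S_2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\S_3&1\end{pmatrix}\begin{pmatrix}1&S_4\\0&1\end{pmatrix}\begin{pmatrix}(D^{T})^{-1}&0\\0&D\end{pmatrix},$$
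where the $S_i$ are symmetric and $D$ is a product of four elementary matrices. If the upper left block vanishes, then $1+S_2S_3=0$ and the upper right block is $S_2D$. Every $A\in GL_2(\mathbb Z)$ occurs in an element of $Sp_4(\mathbb Z)$ with top block row $(0,A)$. Thus $\lambda(Sp_4)=4$ would make every $A$ a product of one symmetric and four elementary matrices.

Each of these five factors is conjugate to its inverse in $PGL_2(\mathbb Z)$. A homogeneous quasimorphism vanishes on such elements, so it would be bounded on $PGL_2(\mathbb Z)$. But this group is non-elementary hyperbolic, and therefore has unbounded homogeneous quasimorphisms [EF]. $\square$

*Proof of Theorem 2.1.* Lemmas 3.1 and 3.2 give $\Gamma=V(U\bar w_0)^kUV$. Moving the factors $\bar w_0$ to the right, we obtain $\lambda(G)\le k+3$. Lemma 3.3 gives the opposite inequality. $\square$

## 4. Proof of Lemma 3.1

### 4.1. Double cosets

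**Lemma 4.1.** *Let $g,g'\in\Gamma$. Suppose that $\Delta_j(g)=\Delta_j(g')=c_j$ and $r_j(g)\equiv r_j(g')\pmod{c_j}$ for all $j$, where the $c_j$ are nonzero and pairwise coprime. Then $g'\in VgU$.*

*Proof.* Over $\mathbb Q$, both elements lie in $N_-HN$ and have the same $H$-component. So $g'=n_-gn$ for a unique pair $(n_-,n)\in N_-(\mathbb Q)\times N(\mathbb Q)$. Uniqueness persists over $\mathbb Q_p$. It therefore suffices to find such a pair over each $\mathbb Z_p$.

Choose $j$ so that $p\nmid c_i$ for all $i\ne j$. The open subscheme where these $\Delta_i$ are invertible is the big cell of the minimal parabolic subgroup attached to $j$. Hence, up to $N_-(\mathbb Z_p)$ on the left and $N(\mathbb Z_p)$ on the right,
$$g=a\,\varphi_j(A),\qquad g'=a\,\varphi_j(A'),\qquad a=\prod_{i\ne j}\alpha_i^\vee(c_i),$$
with $A,A'\in SL_2(\mathbb Z_p)$. The first rows of $A$ and $A'$ are $(c_j,r)$ and $(c_j,r')$, where $r\equiv r'\pmod{c_j}$. An upper unitriangular factor on the right makes these rows equal. The two matrices then differ by a lower unitriangular factor on the left. $\square$

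### 4.2. Integral points of seeds

Label the vertices of the Dynkin diagram *odd* and *even*, so that adjacent vertices have opposite parity. Put $m=kh$. Consider the pairs $(j,n)$ with $1\le n\le m$ and $n$ of the same parity as $j$. We say that $(j,n)$ lies in *row* $j$ and has *level* $n$. Given parameters $t_{j,n}$, define
$$g_0=1,\qquad g_n=g_{n-1}\prod_j u_j(t_{j,n})\,\bar s_j ,$$
the product being over the pairs of level $n$. Any $h$ consecutive levels form a reduced word for $w_0$. So $g_m\in(U\bar w_0)^k$ when the parameters are integers.

Put $M_{j,n}=\Delta_j(g_n)$, with $M_{j,n}=1$ for $n\le0$. For $n$ of parity opposite to that of $j$, put $\Pi_{j,n}=\prod_{i\text{ adjacent to }j}M_{i,n}^{-a_{ij}}$. The properties listed in Section 2 give
$$r_j(g_n)=-M_{j,n-2},\qquad M_{j,n+2}=t_{j,n+2}M_{j,n}+r_j(g_{n+1}). \tag{4.1}$$
The function $\rho_j$ has the same value at $g_n$ and $g_{n+1}$. Applying (2.1) at these two points, we obtain, over any commutative ring,
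$$M_{j,n-2}\,\Pi_{j,n+1}+r_j(g_{n+1})\,\Pi_{j,n-1}\equiv0\pmod{M_{j,n}}. \tag{4.2}$$

Now regard the $M_{j,n}$ as independent variables. By (4.1), the $t_{j,n}$ are rational functions of them. We make these variables into a seed of geometric type in the sense of [BFZ], called the *initial seed*. The levels $m-1$ and $m$ are frozen. The exchange binomial at any other vertex $(j,n)$ is
$$M_{j,n-2}\,\Pi_{j,n+1}+M_{j,n+2}\,\Pi_{j,n-1}; \tag{4.3}$$
compare [Z, Lemma 3.1]. Thus the arrows are $(j,n+2)\to(j,n)$, and $(i,n)\to(j,n+1)$ for adjacent $i$ and $j$.

Here and below, an arrow between vertices in rows $i$ and $j$ means that the first variable enters the binomial of the second with exponent $\max(1,|\alpha_j|^2/|\alpha_i|^2)$. Mutation at a vertex $b$ then acts as follows.

1. Each path $a\to b\to c$ creates one arrow $a\to c$. The exception is when the roots of $a$ and $c$ have a common length different from that of $b$. Then it creates two arrows, or three in type $G_2$.
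2. The arrows at $b$ are reversed, and opposite arrows cancel.

An *integral point* of a seed is an assignment of nonzero integers to its variables such that:

(i) the values at two mutable vertices joined by an arrow are coprime;

(ii) the value at each mutable vertex divides the value of its exchange binomial.

**Proposition 4.2.** *At an integral point of any seed mutation equivalent to the initial one, all the $t_{j,n}$ and all cluster variables take integer values.*

*Proof.* By (4.1), each $t_{j,n}$ is a Laurent polynomial over $\mathbb Z$ in the initial seed, with no frozen variable in the denominator.

Consider the Laurent ring of the adjacent seed obtained by mutating at $(j,n)$. In this ring $M_{j,n}$ divides (4.3), and all other initial variables are invertible. So the only division in the recursion (4.1) that needs justification is the one by $M_{j,n}$. Subtracting (4.2) from (4.3) shows that $M_{j,n}$ divides $M_{j,n+2}-r_j(g_{n+1})$. Hence all the parameters lie in this ring too.

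The exchange matrix has full rank, because its rows $(j,n+2)$ and columns $(j,n)$ form a unitriangular submatrix. For such a seed, an element that is Laurent in it and in all adjacent seeds is Laurent in every seed [BFZ, Corollary 1.9]. This applies to the parameters, and cluster variables are Laurent in every seed as well. No exchange binomial is divisible by a frozen variable, so the order of vanishing along a frozen variable is the same in all seeds. Thus frozen variables never occur in the denominators.

Let $f$ be a parameter or a cluster variable, and let $p$ be a prime. Let $\xi_1,\dots,\xi_s$ be the mutable variables of the given seed whose values are divisible by $p$. Let $\mathcal R$ be the ring generated by the other variables of the seed and the inverses of the other mutable ones. By (i), no two $\xi_i$ are joined by an arrow. So their exchange binomials $P_i=\xi_i\xi_i'$ lie in $\mathcal R$.

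Write $f=\sum_a f_a\xi^a$ with $f_a\in\mathcal R$. For a given $a$, mutate at all $\xi_i$ with $a_i<0$. The Laurent property in the resulting seed shows that $\prod_{a_i<0}P_i^{-a_i}$ divides $f_a$ in $\mathcal R$. Therefore $f\in\mathcal R[\xi_1,\xi_1',\dots,\xi_s,\xi_s']$. By (ii), the value of $f$ is $p$-integral. $\square$

Combining this with (4.1), (4.2) and Lemma 4.1 gives the criterion that we shall use.

**Corollary 4.3.** *Let $g\in\Gamma$ have nonzero, pairwise coprime minors $c_j=\Delta_j(g)$, and put $r_j=r_j(g)$. Suppose that some seed has an integral point with frozen value $c_j$ in each row $j$, satisfying the boundary conditions*
$$\begin{aligned}M_{j,m-2}+r_j&\equiv0\pmod{c_j}&&\text{if row $j$ ends at level }m,\\ M_{j,m-3}\Pi_{j,m}+r_j\Pi_{j,m-2}&\equiv0\pmod{c_j}&&\text{if row $j$ ends at level }m-1,\end{aligned} \tag{4.4}$$
*with $\Pi_{j,m-2}$ prime to $c_j$ in the second case. Then $g\in V(U\bar w_0)^kU$.*

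### 4.3. Three divisibility conditions

A *primitive class* is a set $z_0+L\mathbb Z$ with $L\ge1$ and $\gcd(z_0,L)=1$. An integer is *prime to* a rational number if it is prime to its numerator and denominator.

**Proposition 4.4.** *Let $\mathcal P$ be a primitive class and $R\in\mathbb Q^\times$. Let $E\neq0$ and $b>0$ be coprime integers such that $b$ is odd, $E$ is a square modulo $b$, and $E\mid zb^2-1$ for all $z\in\mathcal P$. Then there are $z\in\mathcal P$, nonzero and prime to $R$, and nonzero integers $x,y$ such that*
$$y\mid Ex^2-1,\qquad Ex\mid zy^2-1,\qquad x\equiv R\pmod z. \tag{4.5}$$
*If $E=\pm1$ and $b=1$, either one of the following changes may be made in (4.5).*

*(a) The term $zy^2$ may be replaced by $z^2y^2$.*

*(b) The last condition may be replaced by $x^2\equiv R\pmod z$, provided that $R>0$ and the Jacobi symbol $\big(\frac R{|z|}\big)$ equals 1 for all $z\in\mathcal P$ prime to 2 and to $R$.*

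Note that (4.5) makes $x$ prime to both $y$ and $z$. We need the following lemma, whose proof is postponed to §4.8.

**Lemma 4.5.** *Let $16\mid L'$, and let $a$ and $(a-1)/2$ be integers prime to $L'$. Let $\theta_1,\dots,\theta_7$ be multiplicatively independent integers. Then for infinitely many primes $q\equiv a\pmod{L'}$, the order of some $\theta_i$ modulo $q$ is divisible by $(q-1)/2$.*

*Proof of Proposition 4.4.* Shrink $\mathcal P=z_0+L\mathbb Z$ so that $L$ is divisible by $16Eb$ and by the numerator and denominator of $R$. Choose $\delta=\pm1$ with $-\delta z_0\equiv1\pmod4$, and a prime $p\equiv-\delta z_0\pmod L$. Then $p\equiv1\pmod4$. Since $x$ may be replaced by $-x$, we may change the sign of $R$ so that $\operatorname{sgn}R=\big(\frac Rp\big)$.

Choose seven distinct primes $d_i>2Lpb^2$ with
$$d_i\equiv1\pmod4,\qquad d_i\equiv R\pmod p,\qquad Ed_i^2\equiv1\pmod b.$$
Impose on $q$ the congruences
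$$q\equiv-1\pmod{Lp(p-1)},\qquad \delta pqb^2\equiv1\pmod{d_1\cdots d_7}.$$
They imply $q\not\equiv1\pmod{d_i}$, so Lemma 4.5 applies with $\theta_i=Ed_i^2$. We obtain a large prime $q$ and a number $d=d_i$ such that $(Ed^2)^{p-1}$ generates the group of squares modulo $q$. Put $z=\delta pq\in\mathcal P$.

Since $q\equiv-1\pmod L$, quadratic reciprocity gives $\big(\frac Rq\big)=\operatorname{sgn}R$. It also gives
$$\Big(\frac dq\Big)=\Big(\frac qd\Big)=\Big(\frac{\delta p}d\Big)=\Big(\frac dp\Big)=\Big(\frac Rp\Big)=\operatorname{sgn}R.$$
So $R/d$ is a square modulo $q$. Hence there is a multiple $s\ge0$ of $p-1$ with
$$d\,(Ed^2)^s\equiv R\pmod z. \tag{4.6}$$

Put $Z=z$, or $Z=z^2$ in case (a). The number $T=(Ed^2+Zb^2-1)/(db)$ is an integer divisible by $E$. The form
$$Q(\xi,\eta)=E\xi^2-T\xi\eta+Z\eta^2$$
satisfies $Q(d,b)=1$. Therefore its reflections $\sigma_1$ and $\sigma_2$ in the vectors $(d,b)$ and $(1,0)$ both preserve $\mathbb Z^2$. Modulo $z$ we have $Q\equiv L_1L_2$, where $L_1=\xi$ and $L_2=E\xi-T\eta$. The formula for a reflection gives
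$$L_1\circ\sigma_1\equiv-d^2L_2,\qquad L_2\circ\sigma_2=-EL_1 .$$
So the vector $(x,y)=(\sigma_1\sigma_2)^s(d,b)$ has $x\equiv d(Ed^2)^s\equiv R\pmod z$. The equation $Q(x,y)=1$ gives the two divisibilities. Clearly $x\ne0$. If $y=0$, then $Ex^2=1$, and we replace $y$ by 1.

In case (b) we keep $R>0$. Then $\big(\frac Rp\big)=1$ because $-\delta p\in\mathcal P$, and we choose the $d_i$ with $d_i^2\equiv R\pmod p$. Both $R$ and $d^2$ are squares modulo $q$, and the group of squares has odd order. So $s$ can be chosen to make the square of the left side of (4.6) congruent to $R$. The rest is unchanged. $\square$

### 4.4. A seed with a double arrow

Choose a vertex $o$ of the Dynkin diagram as follows. In types $D$ and $E$ it is the branch point. In types $B_n$, $C_n$ ($n\ge3$) and $F_4$ it is a vertex lying on both a double and a simple edge. In rank 2 it is either vertex. All edges not containing $o$ are then simple.

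Let $K$ be the set of neighbours of $o$. For $j\in K$ put $e_j=-a_{jo}$ and $f_j=-a_{oj}$. The sum $\kappa=\sum_{j\in K}e_jf_j$ equals 2 in type $B_2$ and 3 otherwise. Put $\nu=7$ if $\kappa=2$, and $\nu=5$ if $\kappa=3$. Declare $o$ odd, and write
$$x=M_{o,\nu-2},\qquad z=M_{o,\nu},\qquad l_j=M_{j,\nu-1}\quad(j\in K).$$
The vertices of level at most $\nu-2$ in rows outside $K\cup\{o\}$ will have value 1 and will not be mutated. We omit them from the formulas.

*Case $\kappa=3$.* Mutate at $(j,2)$ for all $j\in K$. This replaces $(o,3)\to(o,1)$ by a double arrow $(o,1)\rightrightarrows(o,3)$, and cancels the arrows $(o,3)\to(j,4)$. Let $w_j$ be the new variable at $(j,2)$, and put $W=\prod_j w_j^{e_j}$.

*Case $\kappa=2$.* Perform the following mutations, each for all $j\in K$. The table lists their effect apart from reversing arrows.

| mutation at | effect |
|---|---|
| $(j,2)$ | replaces $(o,3)\to(o,1)$ by $(o,1)\to(o,3)$; cancels $(o,3)\to(j,4)$ |
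| $(j,4)$ | creates $(j,2)\to(o,5)$; cancels $(o,5)\to(j,6)$ |
| $(o,1)$, once | cancels $(o,3)\to(j,2)$ |
| $(j,2)$ | creates $(o,1)\rightrightarrows(o,5)$; cancels $(o,5)\to(j,4)$ |

Let $w_j$ and $\beta_j$ be the resulting variables at $(j,4)$ and $(j,2)$, and put $W=M_{o,3}\prod_j\beta_j^{e_j}$.

In both cases let $y$ be the variable now at $(o,1)$. In the new seed, the exchange relations at $y$, $x$ and $l_j$ are
$$yy'=x^2+W,\qquad xx'=zy^2+W,\qquad l_jl_j'=\Pi_{j,\nu}+w_jM_{j,\nu+1}. \tag{4.7}$$
At levels $\ge\nu$ the binomials are still (4.3). All variables of level at most $\nu-2$, other than $x$ and $y$, will have values $\pm1$, chosen so that $W=-1$. Conditions (ii) at $x$ and $y$ are then the first two conditions of (4.5) with $E=1$.

The $l_j$ will be primes congruent to $-1$ modulo 12. Once the other values of level $\ge\nu$ are fixed and prime to $l_j$, condition (ii) at $l_j$ reads
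$$z^{f_j}\equiv w_j\mu_j\pmod{l_j} \tag{4.8}$$
for a given unit $\mu_j$. This is solvable for both signs $w_j$ if $f_j$ is 1 or 3, and for one sign if $f_j=2$.

We can therefore make all the congruences (4.8) solvable while keeping $W=-1$. Indeed, if $\kappa=3$, some $j\in K$ has both $e_j$ and $f_j$ odd, and its sign $w_j$ is at our disposal. If $\kappa=2$, take $\beta_j=1$ and $M_{o,3}=-1$.

Now fix a coprime $g$, and write $c_j=\Delta_j(g)$ and $r_j=r_j(g)$. We have $m=\nu+1$ in types $B_2$, $G_2$, $B_3$, $C_3$ and $D_4$. In all other types $m\ge\nu+2$.

### 4.5. The case $m\ge\nu+2$

We apply Corollary 4.3 to $g$ itself, using the seed of §4.4. By the *condition at* a vertex we mean (ii) if it is mutable, and (4.4) if it is frozen.

Every mutable variable of level $\ge\nu-1$, except $z$, will be a prime congruent to $-1$ modulo 12. It will differ from the primes chosen earlier and divide no $c_j$. Each time, we prescribe only unit residues modulo pairwise coprime numbers prime to 6. So Dirichlet's theorem provides such a prime.

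For $n\ge\nu-1$, the condition at $(j,n+2)$ prescribes $M_{j,n}$ modulo $M_{j,n+2}$ in terms of $r_j$ and values of level greater than $n$. We use it to choose the values of levels $m-2,\dots,\nu+1$, in this order. On each variable $M_{j,\nu}$, including $z$, we impose the condition at $(j,\nu+2)$. We also require $M_{j,\nu}\equiv1$ modulo all values of level $\nu+1$. The condition at $(j,\nu+1)$ then becomes a definite congruence for $M_{j,\nu-1}$, which we impose as well.

It remains to satisfy the conditions at levels $\nu-1$ and $\nu$. Each row $j$ has exactly one variable $\zeta_j$ at these levels. Thus $\zeta_o=z$, and $\zeta_j=l_j$ for $j\in K$. Root the Dynkin tree at $o$, and choose the $\zeta_j$ with $j\ne o$ in order of decreasing distance from $o$.

Suppose that $i\notin K\cup\{o\}$ has parent $j$. Apart from $\zeta_j$, the condition at $\zeta_i$ involves only the value 1, values of level greater than $\nu$, and the $\zeta$'s of the children of $i$. The variable $\zeta_j$ occurs in it to the first power, since the edge $\{i,j\}$ is simple. So we can meet this condition when choosing $\zeta_j$.

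Finally, impose on $z$ a solution of (4.8) for each $j\in K$. All the requirements on $z$ together define a primitive class. The condition at $z$ itself is
$$x\equiv-M_{o,\nu+2}\,\Pi_{o,\nu-1}/\Pi_{o,\nu+1}\pmod z .$$
Proposition 4.4, with $E=b=1$, supplies $x$, $y$ and $z$. Condition (i) holds: $z$ is prime to its neighbours by construction, and the only neighbours of $x$ or $y$ with values other than $\pm1$ are those in the coprime pairs $\{x,y\}$ and $\{x,z\}$. This proves Lemma 3.1 in the present case, with $v=1$.

### 4.6. The case $m=\nu+1$, $c_o\ne\pm1$

Here $K\cup\{o\}$ is the whole diagram, $z$ is frozen, and $r_o\ne0$. Replace $g$ by $gv_o(t)$, where $t$ is a multiple of $\prod_{j\in K}c_j$. This preserves $r_o$, and for $j\in K$ it preserves $c_j$ and $r_j\bmod c_j$. The new minor $z=c_o+tr_o$ runs through a primitive class, and stays prime to each $c_j$ with $j\in K$.

Choose distinct primes $l_j\equiv-1\pmod{12}$ with $l_j\equiv-r_j\pmod{c_j}$, not dividing $r_o\prod_{j\in K}c_j$. This gives (4.4) in the rows $j\in K$. Restrict $z$ further by (4.8). The boundary condition in row $o$ is
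$$x\equiv-r_o\prod_{j\in K}(l_j/c_j)^{e_j}\pmod z .$$
Proposition 4.4, with $E=b=1$, and Corollary 4.3 finish this case.

### 4.7. The case $m=\nu+1$, $c_o=\pm1$

If all $c_j=\pm1$, apply Corollary 4.3 to the initial seed with all mutable values 1. Otherwise, in rank 2, take the other vertex as $o$ and use §4.6. We are left with types $B_3$, $C_3$ and $D_4$, with $c_j\ne\pm1$ for some $j\in K$.

Right multiplication by $\prod_{j\in K}v_j(t_j)$ preserves $c_o$ and the $r_j$ with $j\in K$, and replaces $c_j$ by $c_j+t_jr_j$. So each $c_j\ne\pm1$ can be varied independently in a primitive class.

Choose $p\in K$ joined to $o$ by a simple edge, with $c_p\ne\pm1$ if possible. Put $K'=K\setminus\{p\}$, so that $\sum_{j\in K'}e_jf_j=2$. Below, $j$ runs over $K'$. We write $j'$ for the other element of $K'$ in type $D_4$, and put $j'=j$ otherwise.

This time declare $o$ even. Give $(o,4)$ the value 1, and omit it together with $(o,6)$. Name the remaining vertices
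$$Y=(p,1),\quad x=(p,3),\quad c_p=(p,5),\quad C=(o,2),\quad B_j=(j,1),\quad D_j=(j,3),\quad c_j=(j,5).$$
Starting from the initial seed, mutate as in the table. It lists all arrows involving a mutable vertex, except $c_p\to x$, which is present throughout.

| step | mutation at | arrows afterwards |
|---|---|---|
| 1 | $Y$, all $B_j$ | $C\to Y\to x$, $\ C\to B_j\to D_j$, $\ c_j\to D_j$ |
| 2 | $Y$ | $x\to Y\to C\to x$, $\ C\to B_j\to D_j$, $\ c_j\to D_j$ |
| 3 | $C$ | $x\to C\to Y\to B_j\to C$, $\ B_j\to D_j$, $\ c_j\to D_j$ |
| 4 | all $B_j$ | $x\to C$, $\ Y\to C\to B_j\to Y$, $\ Y\to D_j\to B_j$, $\ c_j\to D_j$ |
| 5 | $C$ | $C\to x\to B_j\to C$, $\ C\to Y\to D_j\to B_j$, $\ c_j\to D_j$ |
| 6 | all $D_j$ | $C\to x\to B_j\to C$, $\ C\to Y\to B_j\to D_j\to Y$, $\ D_j\to c_j\to B_j$ |
| 7 | $Y$ | $C\to x\to B_j\to Y\to C$, $\ Y\to D_j\to B_{j'}$, $\ D_j\to c_j\to B_j$ |
| 8 | all $B_j$ | $x\rightrightarrows Y$, $\ Y\to C\to x$, $\ Y\to B_j\to x$, $\ B_{j'}\to D_j\to c_j\to Y$, $\ B_j\to c_j$ |

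Finally, mutate once more at $Y$. Let $y,\gamma,\beta_j,\varepsilon_j$ be the resulting variables at $Y,C,B_j,D_j$. Put $A=\prod_jc_j^{e_j}$ and $W=\gamma\prod_j\beta_j^{e_j}$. The exchange relations at $y$, $x$ and $\varepsilon_j$ are
$$yy'=Ax^2+W,\qquad xx'=c_py^2+W,\qquad \varepsilon_j\varepsilon_j'=\beta_{j'}+c_j. \tag{4.9}$$
We shall take $\beta_j=\pm1$, and $\gamma=\pm1$ so that $W=-1$.

Let $\tilde\beta_j$ be the variable at $B_j$ after step 4. At an integral point all cluster variables are integers. So the exchanges in steps 6 and 8, and the first relation in (4.9), give
$$M_{j,3}\,\varepsilon_j\equiv\tilde\beta_j,\qquad \tilde\beta_j\beta_j\equiv (y')^{f_j},\qquad yy'\equiv-1\pmod{c_j}.$$
The sign of $\varepsilon_j$ plays no role in (i) and (ii), and can be adjusted last. Consequently the boundary conditions (4.4) reduce to
$$x\equiv-c_or_p\pmod{c_p},\qquad r_j\,\varepsilon_j\,y^{f_j}\equiv\pm1\pmod{c_j}\quad(j\in K'). \tag{4.10}$$

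**Case 1: $c_p\ne\pm1$.** Take $\beta_j=1$ and $\varepsilon_j=\pm1$. Move each $c_j\ne\pm1$, $j\in K'$, within its class so that the numbers $|c_j|$ become distinct primes congruent to 3 modulo 4 and not dividing $r_p$. This is possible because $c_j$ may have either sign.

Modulo such a prime, every unit is a square up to sign, and every square is the square of a square. So there is a prime $b\equiv1\pmod4$ which is a square modulo each $c_j$ and satisfies $r_jb^{f_j}\equiv\pm1\pmod{c_j}$. By reciprocity, $A$ is a square modulo $b$.

Restrict the class of $z=c_p$ by $zb^2\equiv1\pmod A$. Apply Proposition 4.4 with $E=A$ and $R=-c_or_p$. By (4.9), this gives an integral point. Since $A\mid zy^2-1$, we have $y\equiv\pm b\pmod{c_j}$, and (4.10) follows.

**Case 2: $c_p=\pm1$.** Then $K'=\{j\}$, $e_jf_j=2$ and $c_j\neq\pm1$. Put $z=c_j$. Conditions (ii) at $x$ and $y$ read
$$x\mid c_py^2-1,\qquad y\mid z^{e_j}x^2-1 .$$
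We use Proposition 4.4 with $E=c_p$ and $b=1$, interchanging $x$ and $y$.

If $(e_j,f_j)=(2,1)$, take $\beta_j=1$ and $\varepsilon_j=\pm1$, and apply variant (a) with $R=1/r_j$.

If $(e_j,f_j)=(1,2)$, first shrink the class of $z$ so that its modulus is divisible by $8r_j$. Choose a prime $\ell\equiv3\pmod4$ not dividing this modulus. Take $\varepsilon_j=\pm\ell$, and impose $z\equiv-\beta_j\pmod\ell$, which is condition (ii) at $\varepsilon_j$. Put $R=1/(\ell|r_j|)$. The symbol $\big(\frac{|r_j|}{|z|}\big)$ is constant on the class of $z$, while
$$\Big(\frac\ell{|z|}\Big)=(-1)^{(z-1)/2}\Big(\frac z\ell\Big)=-(-1)^{(z-1)/2}\beta_j .$$
So one choice of $\beta_j=\pm1$ makes $\big(\frac R{|z|}\big)=1$ on the whole class. Variant (b) then gives (4.10).

In both cases Corollary 4.3 applies.

### 4.8. Proof of Lemma 4.5

Under our hypotheses, Heath-Brown [HB, Lemma 1] shows that there are $\gg X/\log^2X$ primes $q\le X$, $q\equiv a\pmod{L'}$, for which $n=(q-1)/2$ is either a prime or a product of two primes, each at least $n^{1/4}$. We now argue as Gupta and Murty do in [GM].

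Suppose that such a $q$ divides no $\theta_i$, and that no $\theta_i$ has order divisible by $n$. Then each $\theta_i$ is an $\ell$th power modulo $q$ for some prime $\ell\mid n$. Four of them share the same $\ell$, so they generate a group of order at most $2X^{3/4}$.

Put $S=(2X^{3/4})^{1/4}$. By the pigeonhole principle, $q$ divides the numerator of $\theta-1$, where $\theta\neq1$ is a product of powers of these four numbers with exponents at most $S$ in absolute value. There are $O(S^4)$ such numerators, each with $O(S)$ prime factors. This accounts for only $O(X^{15/16})$ primes $q$. $\square$

Lemma 3.1, and with it Theorem 2.1, is now established.

## 5. Some examples and applications

### 5.1. An integral point in type $G_2$

Choose $o$ so that $(e_j,f_j)=(3,1)$, and write $M_n$ for the variable of level $n$. With $w_j=-1$, the seed of §4.4 corresponds to
$$(M_1,\dots,M_6)=(y,\ -x-l_jy,\ x,\ l_j,\ z,\ c_j).$$
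Take $z=11$, $d=2$ and $E=b=1$. The conic of §4.3 is $x^2-7xy+11y^2=1$, and $\sigma_1\sigma_2$ sends $(2,1)$ to $(19,8)$. With $l_j=c_j=1$ we obtain the sequence $(8,-27,19,1,11,1)$. The nontrivial divisibilities in the initial seed are
$$8\mid(-27)^3+19,\qquad 27\mid19+8,\qquad 19\mid8+11\cdot(-27)^3 .$$
Thus the double coset with $\Delta_o=11$, $\Delta_j=1$ and $r_o\equiv3\pmod{11}$ meets $U\bar w_0$.

### 5.2. Unipotent elements and opposite flags

Call the $\Gamma$-conjugates of $B$ *integral flags*. Two of them are *opposite over $\mathbb Z$* if the pair is $\Gamma$-conjugate to $(B,B_-)$.

**Proposition 5.1.** *Let $G$ be of type other than $A_n$ and $B_2$, with root system $\Phi$.*

*(1) Every element of $G(\mathbb Z)$ is a product of three unipotent elements of $G(\mathbb Z)$. It is also a product of $2|\Phi|$ root elements taken in a fixed order.*

*(2) Any two integral flags are the ends of a chain $F_0,F_1,F_2,F_3$ of integral flags in which consecutive members are opposite over $\mathbb Z$.*

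*Proof.* Write $g=vuv'u'$ by Theorem 2.1. Then $g=(vuv^{-1})(vv')u'$, and each of $v,u,v',u'$ is a product of $|\Phi|/2$ root elements. This proves (1).

For (2), we may assume that the two flags are $B_-$ and $g\cdot B$, where the dot denotes conjugation. The chain is $B_-,\ v\cdot B,\ vu\cdot B_-,\ vuv'\cdot B$. $\square$

For instance, 24 root elements suffice in $G_2(\mathbb Z)$ and 36 in $Sp_6(\mathbb Z)$. The factorization of length five shows that 20 suffice in $Sp_4(\mathbb Z)$.

**Remark 5.2.** In type $A_n$ with $n\ge8$, take any interior vertex as $o$. Then $\kappa=2$, $\nu=7$ and $m=n+1\ge\nu+2$, so §4.5 applies and again gives $\lambda(G)=4$. We do not determine $\lambda(G)$ for the types $A_2,\dots,A_7$.
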